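\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\paragraph}[1]{\medskip\emph{#1}.}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\met}{\mathsf g}
\newcommand{\dist}{\mathsf d}
\newcommand{\Cb}{\overline C}
\newcommand{\Conv}{\mathrm{Conv}_W}
\newcommand{\diff}{\mathop{}\!\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ad}{Ad}
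\DeclareMathOperator{\arcosh}{arcosh}

\begin{document}
\title{Log-concavity of Heat Kernels on Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Heat kernel, symmetric space, log-concavity, Weyl chamber, Pr\'ekopa's theorem}

\begin{abstract}
We prove that the heat kernel $p_t$ of every Riemannian symmetric space $M$ of noncompact type is geodesically log-concave. More precisely, $e^{\dist(x,y)^2/4t}p_t(x,y)$ is log-concave on $M\times M$. This gives the Hessian bound $-\Hess\log p_t(x,\cdot)\ge \met/2t$, whose constant is optimal for every $M$ and every $t$. Log-concavity was known for real hyperbolic spaces and, through an explicit formula, for complex groups. The proof rests on a pathwise property of radial Brownian motion: it is a convex function of its driving path with respect to the dominance order. We deduce the log-concavity of Harish-Chandra's $\Xi$-function and of the Dirichlet ground states of isotropy-invariant convex domains, the convexity of the superlevel sets of Green functions, and the uniqueness of diffusion means. Finally, for spaces of rank one and for complex groups, we prove a Pr\'ekopa theorem: the convolution of two isotropy-invariant log-concave functions is log-concave.
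\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\paragraph{Heat kernels on symmetric spaces}
Let $M=G/K$ be a Riemannian symmetric space of noncompact type, with metric $\met$, distance $\dist$ and base point $o=eK$. We study the kernel $p_t(x,y)$ of the heat semigroup $P_t=e^{t\Delta}$. The hyperbolic spaces are the examples of rank one. The basic example of higher rank is $\mathrm{SL}(N,\R)/\mathrm{SO}(N)$, the space of positive definite matrices with determinant one. The size of $p_t$ is known up to multiplicative constants \cite{AJ,AO}, but such bounds do not determine the sign of its second derivatives.

\paragraph{Log-concavity}
A function $f\ge0$ is \emph{log-concave} if
\[
f(c(\theta))\ge f(c(0))^{1-\theta}f(c(1))^{\theta},\qquad 0<\theta<1,
\]
for every geodesic $c$. The log-concavity of the Gaussian kernel is the starting point of the convexity theory of Brascamp and Lieb \cite{BL} for heat flows and ground states in $\R^n$. Much of that theory fails in negative curvature. For instance, the ground state of a convex domain in the hyperbolic plane can have a non-convex superlevel set \cite{Shih}.

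It is therefore a basic question whether the heat kernel itself is still log-concave. Ishige, Salani and Takatsu \cite[Cor.~1.3]{IST} proved that it is on real hyperbolic spaces. When $G$ is complex, a positive answer can be read from Gangolli's elementary formula for $p_t$ \cite{Gan}. As far as we know, the question has remained open in higher rank otherwise, already for real $3\times3$ positive definite matrices.

\paragraph{Main results}
We answer the question for all symmetric spaces of noncompact type.

\begin{thm}[Thm.~\ref{t:kernel}, Prop.~\ref{p:sharp}]\label{i:main}
For every $t>0$, the function
\[
(x,y)\longmapsto e^{\dist(x,y)^2/4t}\,p_t(x,y)
\]
is log-concave on $M\times M$. In particular, $p_t$ is log-concave on $M\times M$, and
\begin{equation}\label{e:hess}
-\Hess\log p_t(x,\cdot)\ \ge\ \frac1{2t}\,\met,\qquad x\in M .
\end{equation}
The constant $1/2t$ is optimal for every $M$ and every $t>0$.
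\end{thm}

For positive definite matrices, the midpoint of $A$ and $B$ is the geometric mean $A\#B$, so that
\[
p_t(A_0\#A_1,B_0\#B_1)^2\ge p_t(A_0,B_0)\,p_t(A_1,B_1).
\]
The bound \eqref{e:hess} is the reverse of Hamilton's matrix Harnack inequality \cite{Ham}, which holds on symmetric spaces of compact type.

\paragraph{Heat flow and ground states}
Thm.~\ref{i:main} is a limiting case of the following statement on the heat flow.

\begin{thm}[Thm.~\ref{t:flow}]\label{i:flow}
Let $\tau\in(0,\infty]$, and let $f:M\to[0,\infty)$ be $K$-invariant and upper semicontinuous. If $e^{\dist(o,\cdot)^2/4\tau}f$ is log-concave, then so is $e^{\dist(o,\cdot)^2/4(\tau+t)}P_tf$ for every $t>0$.
\end{thm}

For $\tau=\infty$, it says that $P_t$ preserves the class of $K$-invariant log-concave functions.

\begin{cor}[\S\ref{ss:ground}]\label{i:ground}
The following functions are log-concave:
\begin{enumerate}[(a)]
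\item Harish-Chandra's spherical function $\Xi=\varphi_0$;
\item the first Dirichlet eigenfunction of every bounded $K$-invariant convex domain in $M$, and in particular of every geodesic ball.
\end{enumerate}
\end{cor}

\paragraph{Green functions}
For $a\ge0$, let $R_a(x,y)=\int_0^\infty e^{-at}p_t(x,y)\diff t$. In rank one, the superlevel sets of $R_a(x,\cdot)$ are balls. In higher rank $R_a$ need not be a function of the distance, but these sets remain convex.

\begin{thm}[\S\ref{s:green}]\label{i:green}
For every $a\ge0$ and $c>0$, the set $\{R_a\ge c\}$ is convex in $M\times M$.
\end{thm}

\paragraph{Diffusion means}
Eltzner, Hansen, Huckemann and Sommer \cite{EHHS} define the \emph{diffusion means} of a probability measure $\mu$ as the minimisers of
\[
L_t(y):=-\int_M\log p_t(x,y)\diff\mu(x).
\]
These are the maximum likelihood starting points of a Brownian motion. On a general manifold they need not be unique.

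\begin{cor}[\S\ref{ss:ground}]\label{i:mean}
If $\mu$ has finite second moment, then $L_t$ has a unique minimiser $y_t$ for every $t>0$, and $L_t(y)\ge L_t(y_t)+\dist(y,y_t)^2/4t$ for all $y\in M$.
\end{cor}

\paragraph{Generalisation beyond the heat kernel}
For two classes of spaces, the heat kernel may be replaced by an arbitrary invariant log-concave kernel. This extends Pr\'ekopa's theorem on convolutions in $\R^n$ \cite{Pre}.

\begin{thm}[\S\ref{s:conv}]\label{i:conv}
Suppose that $M$ has rank one or that $G$ is complex. Let $f_1,f_2$ be $K$-invariant, upper semicontinuous and log-concave. If $f_1*f_2$ is finite everywhere, then it is log-concave.
\end{thm}

We do not prove Thm.~\ref{i:conv} for other spaces. All the preceding statements hold without this restriction.

\subsection*{Comparison with the rank-one case}
On a real hyperbolic space, the radial heat equation is one-dimensional and its drift is a multiple of $\coth r$. The convexity of this drift is a hypothesis of the maximum principle argument in \cite[Thm.~1.3]{IST}.

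In higher rank the drift is a vector field on a Weyl chamber. For positive definite matrices it describes ordered particles on the line with pair repulsion $\coth(x_i-x_j)$, and its coordinates are in general neither convex nor concave. We show that it is convex for the \emph{dominance order}, and that its flow preserves this order. Consequently, the radial Brownian motion is a convex function of its starting point and its driving path (Prop.~\ref{p:convex}). Invariant convex functions are increasing for the same order, so Pr\'ekopa's theorem can be applied to the Gaussian law of the driving path.

\subsection*{Comparison with Literature}
Recent work on log-concavity in curved spaces has mostly concerned boundary value problems. Log-concavity of ground states was proved for horoconvex domains of the hyperbolic plane in \cite{DENW}, while it fails for some convex domains of $\mathbb{CP}^n$ \cite{CP}. Concavity principles on locally symmetric spaces of nonnegative curvature are given in \cite{AL}. For balls in real hyperbolic spaces, Cor.~\ref{i:ground}(b) and a stronger power concavity are in \cite{IST}.

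Several of our tools have earlier sources. The use of Pr\'ekopa's theorem on discretised paths goes back to \cite{BL}; see \cite{Bor} for related stochastic arguments. Order preservation for cooperative systems is due to Kamke \cite{Kam}, and convex dependence on the initial value for convex cooperative systems is proved in \cite{KMS}. The proof of Thm.~\ref{i:green} adapts the two-point method of Gabriel \cite{Gab} and Caffarelli--Spruck \cite{CS}. The complex case of Thm.~\ref{i:conv} relies on Berndtsson's theorem on Bergman kernels \cite{Ber}.

\subsection*{Outlook for further study}
We expect Thm.~\ref{i:conv} to hold for every $M$. Our proofs use either the transitivity of a compact group on the spheres of the root spaces, or a circle acting holomorphically on the nilpotent Iwasawa subgroup. Neither argument applies to $\mathrm{SL}(3,\R)$.

\subsection*{Outline of the article}
Section~\ref{s:pre} fixes notation and states the results that we quote. Section~\ref{s:ito} proves the pathwise convexity. Section~\ref{s:heat} treats the heat flow, the heat kernel and the corollaries. Green functions and convolutions are studied in Sections~\ref{s:green} and~\ref{s:conv}. The Appendix contains the existence statements for the radial equation.

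\section{Notation and Preliminaries}\label{s:pre}

\subsection{Roots and the dominance order}
We refer to \cite{Hel1,Hel2} for the structure theory. Let $G$ be the identity component of the isometry group of $M$, and let $\mathfrak g=\mathfrak k\oplus\fp$ be the Cartan decomposition. Fix a maximal abelian subspace $\fa\subset\fp$, of dimension $r$, and identify it with its dual by the metric. We use the following symbols:
\begin{enumerate}[(a)]
\item $\Sigma^+$ for the positive restricted roots, $m_\alpha\ge1$ for their multiplicities, and $\rho=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\alpha$;
\item $\alpha_1,\dots,\alpha_r$ for the simple roots, and $\omega_1,\dots,\omega_r$ for the dual basis;
\item $W$ for the Weyl group, $C$ for the open positive chamber, and $H^+$ for the unique point of the orbit $WH$ in $\Cb$.
\end{enumerate}
The \emph{dominance order} on $\fa$ is defined by
\[
H\preceq H'\iff H'-H\in\sum_{j=1}^r\R_+\alpha_j\iff\ip\lambda H\le\ip\lambda{H'}\ \text{ for all }\lambda\in\Cb .
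\]
For $\lambda\in\Cb$ one has $\ip\lambda{H^+}=\max_{w\in W}\ip\lambda{wH}$. It follows that
\begin{equation}\label{e:sub}
(H+H')^+\preceq H^++(H')^+ .
\end{equation}

The Cartan projection $\sigma:G\to\Cb$ is defined by $g\in Ke^{\sigma(g)}K$. For $x=go$ and $y=g'o$, we put $\sigma(x,y):=\sigma(g^{-1}g')$, so that $|\sigma(x,y)|=\dist(x,y)$. A $K$-invariant function $f$ on $M$ is determined by the $W$-invariant function $f^\flat(H):=f(e^Ho)$. We write $p_t^\flat:=p_t(o,\cdot)^\flat$. Then $p_t(x,y)=p_t^\flat(\sigma(x,y))$.

\subsection{Radial parts}\label{ss:rad}
Define
\[
b(H):=\sum_{\alpha\in\Sigma^+}m_\alpha\coth\ip\alpha H\,\alpha,\qquad H\in C .
\]
If $f$ is smooth and $K$-invariant, then by \cite[Ch.~II, \S3]{Hel1},
\begin{equation}\label{e:rad}
(\Delta f)^\flat=\Delta_\fa f^\flat+\ip b{\nabla f^\flat}\quad\text{on }C .
\end{equation}
The function $\ip\alpha{\nabla f^\flat}$ vanishes on the wall $\alpha^\perp$. By continuity, \eqref{e:rad} therefore extends to $H\in\Cb$ if the term of each root with $\ip\alpha H=0$ is replaced by $m_\alpha|\alpha|^{-2}\Hess f^\flat(\alpha,\alpha)$.

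Let $(Y_s)$ be the Brownian motion on $M$ with generator $\Delta$. If $Y_0=e^Ho$ with $H\in C$, then $Z_s=\sigma(o,Y_s)$ stays in $C$ almost surely, and
\begin{equation}\label{e:sde}
Z_s=H+\sqrt2B_s+\int_0^sb(Z_u)\diff u
\end{equation}
for a standard Brownian motion $B$ in $\fa$; see, e.g., \cite{Sch}. The walls are avoided because their preimage in $M$ is a finite union of submanifolds of codimension at least two.

\subsection{Invariant convex functions}
Let $\Conv$ be the set of $W$-invariant lower semicontinuous convex functions $F:\fa\to\R\cup\{+\infty\}$ with $F\not\equiv+\infty$. Averaging over $W$ shows that $F\ge F(0)\in\R$. Every $F\in\Conv$ is the increasing limit of the finite functions
\begin{equation}\label{e:moreau}
F^{(j)}(H):=\inf_{H'\in\fa}\bigl(F(H')+j|H-H'|^2\bigr),
\end{equation}
which belong to $\Conv$ and are bounded below by $F(0)$.

We use the following standard fact \cite[Ch.~6]{BQ}. For each $i\le r$ there are a number $n_i>0$ and a representation $\pi_i$ of $G$ on a finite-dimensional complex Hilbert space, with $\pi_i(K)$ unitary and $\diff\pi_i(\fp)$ Hermitian, such that
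\begin{equation}\label{e:rep}
\log\|\pi_i(g)\|=n_i\ip{\omega_i}{\sigma(g)},\qquad g\in G .
\end{equation}
If $G$ is complex, $\pi_i$ can be chosen holomorphic. The next lemma is well known, and we include its short proof.

\begin{lem}\label{l:inv}
Let $F\in\Conv$.
\begin{enumerate}[(a)]
\item For $H\in\Cb$ we have $F(H)=\sup_{\lambda\in\Cb}\bigl(\ip\lambda H-F^*(\lambda)\bigr)$, where $F^*$ is the Legendre transform. In particular, $F$ is $\preceq$-increasing on $\Cb$.
\item If $(x_\theta)$ and $(y_\theta)$ are geodesics in $M$, then
\[
\sigma(x_\theta,y_\theta)\preceq(1-\theta)\sigma(x_0,y_0)+\theta\sigma(x_1,y_1),\qquad 0\le\theta\le1 .
\]
\item The function $(x,y)\mapsto F(\sigma(x,y))$ is convex on $M\times M$.
\end{enumerate}
\end{lem}

\begin{proof}
(a): We have $F=F^{**}$, and $F^*$ is $W$-invariant. On each $W$-orbit, $\ip\cdot H$ is maximal at the point lying in $\Cb$.

(b): Write $x_\theta=ge^{\theta X}o$ and $y_\theta=g'e^{\theta X'}o$ with $X,X'\in\fp$. The matrix function
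\[
\zeta\longmapsto e^{-\zeta\diff\pi_i(X)}\,\pi_i(g^{-1}g')\,e^{\zeta\diff\pi_i(X')}
\]
is entire, and its norm depends only on $\operatorname{Re}\zeta$. By the three-lines theorem and \eqref{e:rep}, the function $\theta\mapsto\ip{\omega_i}{\sigma(x_\theta,y_\theta)}$ is convex for every $i$.

(c): Combine (b) with the monotonicity and the convexity of $F$.
\end{proof}

Since $e^{\fa}o$ is a totally geodesic flat, a non-zero $K$-invariant upper semicontinuous function $f$ is log-concave if and only if $-\log f^\flat\in\Conv$.

\subsection{Marginals}
We quote two theorems.

\begin{thm}[Pr\'ekopa \cite{Pre}]\label{t:pre}
Let $U\subset\R^k$ be convex and let $\phi$ be convex on $U\times\R^m$. If $\int e^{-\phi(x,\xi)}\diff\xi$ is finite for every $x\in U$, then it is a log-concave function of $x$.
\end{thm}

\begin{thm}[Berndtsson {\cite[Thm.~1.1]{Ber}}]\label{t:ber}
Let $\phi$ be plurisubharmonic on $\mathbb C^k\times\mathbb C^m$, and let
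\[
\mathcal K(\zeta):=\sup\Bigl\{|h(0)|^2:\ h\text{ entire on }\mathbb C^m,\ \int_{\mathbb C^m}|h|^2e^{-\phi(\zeta,\cdot)}\le1\Bigr\}
\]
be the weighted Bergman kernel at the origin. Then $\log\mathcal K$ is plurisubharmonic or identically $-\infty$.
\end{thm}

\section{Convexity of the radial motion}\label{s:ito}
In this section we prove that the solution of \eqref{e:sde} depends convexly on its driving path. We allow an additional linear drift, which will produce the Gaussian factor in Thm.~\ref{i:main}.

\subsection{The drift}

\begin{lem}\label{l:drift}
The vector field $b$ has the following properties.
\begin{enumerate}[(a)]
\item {\rm(Convexity)} For $H,H'\in C$ and $0\le\theta\le1$,
\[
b\bigl((1-\theta)H+\theta H'\bigr)\preceq(1-\theta)b(H)+\theta b(H').
\]
\item {\rm(Cooperativity)} For $H\in C$, the matrix of $Db(H)$ in the basis $\alpha_1,\dots,\alpha_r$ has nonnegative off-diagonal entries.
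\end{enumerate}
\end{lem}

\begin{proof}
(a): The function $\coth$ is convex on $(0,\infty)$, and $\alpha\succeq0$ for every $\alpha\in\Sigma^+$.

(b): Let $i\ne j$. The entry in question is
\[
\ip{\omega_i}{Db(H)\alpha_j}=-\sum_{\alpha\in\Sigma^+}m_\alpha\frac{\ip{\omega_i}\alpha\ip\alpha{\alpha_j}}{\sinh^2\ip\alpha H}.
\]
Roots proportional to $\alpha_j$ do not contribute. Let $\Sigma_j$ be the set of the other positive roots. The reflection $s_j$ in $\alpha_j^\perp$ permutes $\Sigma_j$, preserves $m_\alpha$ and $\ip{\omega_i}\alpha$, and reverses the sign of $\ip\alpha{\alpha_j}$. Pairing $\alpha$ with $s_j\alpha$, we find that the entry equals
\[
\sum_{\substack{\alpha\in\Sigma_j\\ \ip\alpha{\alpha_j}>0}}m_\alpha\ip{\omega_i}\alpha\ip\alpha{\alpha_j}
\biggl(\frac1{\sinh^2\ip{s_j\alpha}H}-\frac1{\sinh^2\ip\alpha H}\biggr).
\]
In each term, $\alpha-s_j\alpha$ is a positive multiple of $\alpha_j$, so that $0<\ip{s_j\alpha}H<\ip\alpha H$. As $\ip{\omega_i}\alpha\ge0$, every term is nonnegative.
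\end{proof}

\subsection{The solution map}
Fix $t>0$ and a continuous function $\kappa:[0,t]\to[0,\infty)$. For a continuous path $\gamma:[0,t]\to\fa$ with $\gamma_0\in C$, consider the equation
\begin{equation}\label{e:ito}
Z_s=\gamma_s+\int_0^s\bigl(b(Z_u)-\kappa(u)Z_u\bigr)\diff u,\qquad 0\le s\le t .
\end{equation}
Since $b$ is locally Lipschitz, \eqref{e:ito} has at most one continuous solution with values in $C$. Let $\mathcal D$ be the set of paths for which it exists, and denote it by $Z[\gamma]$. The next lemma is proved in the Appendix.

\begin{lem}\label{l:exist}
The following hold.
\begin{enumerate}[(a)]
\item In the uniform topology, $\mathcal D$ is open and $\gamma\mapsto Z[\gamma]$ is continuous.
\item $\mathcal D$ contains every Lipschitz path starting in $C$.
\item For every $H\in C$, the path $H+\sqrt2B$ belongs to $\mathcal D$ almost surely.
\end{enumerate}
\end{lem}

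\begin{prop}[Pathwise convexity]\label{p:convex}
Let $\gamma^0,\gamma^1$ be Lipschitz paths starting in $C$, and let $\gamma^\theta=(1-\theta)\gamma^0+\theta\gamma^1$ with $0\le\theta\le1$. Then
\[
Z_s[\gamma^\theta]\preceq(1-\theta)Z_s[\gamma^0]+\theta Z_s[\gamma^1],\qquad 0\le s\le t .
\]
\end{prop}

\begin{proof}
Write $Z^\theta=Z[\gamma^\theta]$, $\bar Z=(1-\theta)Z^0+\theta Z^1$ and $D=\bar Z-Z^\theta$. The driving paths cancel in $D$. Hence $D$ is of class $C^1$, $D_0=0$, and $\dot D_s=A_sD_s+S_s$, where
\[
A_s:=\int_0^1Db(Z^\theta_s+uD_s)\diff u-\kappa(s)\,\mathrm{Id},\qquad
S_s:=(1-\theta)b(Z^0_s)+\theta b(Z^1_s)-b(\bar Z_s).
\]
The segment from $Z^\theta_s$ to $\bar Z_s$ lies in $C$, so $A$ and $S$ are well defined and continuous on $[0,t]$.

We work in the basis of simple roots. By Lem.~\ref{l:drift}, $S_s$ has nonnegative coordinates, and there is $c>0$ such that $A_s+c\,\mathrm{Id}$ has nonnegative entries for all $s$. The function $U_s=e^{cs}D_s$ solves
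\[
U_s=\int_0^s\bigl((A_u+c\,\mathrm{Id})U_u+e^{cu}S_u\bigr)\diff u .
\]
The Picard iterates of this linear equation, started from $0$, have nonnegative coordinates and converge to $U$. Thus $D_s\succeq0$.
\end{proof}

\begin{cor}\label{c:FK}
Let $F,J\in\Conv$ be finite, and define
\[
\Phi(\gamma):=F(Z_t[\gamma])+\frac12\int_0^t\kappa(s)J(Z_s[\gamma])\diff s,\qquad\gamma\in\mathcal D .
\]
Then $H\mapsto\E\,e^{-\Phi(H+\sqrt2B)}$ is log-concave on $C$.
\end{cor}

\begin{proof}
By Prop.~\ref{p:convex} and Lem.~\ref{l:inv}(a), $\Phi$ is convex on the set of Lipschitz paths starting in $C$. Let $B^N$ be the piecewise linear interpolation of $B$ at the times $jt/N$. It is a linear function of a standard Gaussian vector $\xi\in\fa^N$. Hence
\[
(H,\xi)\longmapsto\Phi(H+\sqrt2B^N)+\tfrac12|\xi|^2
\]
is convex on $C\times\fa^N$. By Thm.~\ref{t:pre}, $H\mapsto\E\,e^{-\Phi(H+\sqrt2B^N)}$ is log-concave.

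For each $H\in C$, Lem.~\ref{l:exist}(a) and (c) give $\Phi(H+\sqrt2B^N)\to\Phi(H+\sqrt2B)$ almost surely. Since $\Phi$ is bounded below, the expectations converge. Log-concavity is preserved by pointwise limits.
\end{proof}

\section{Log-concavity of the heat kernel}\label{s:heat}

\subsection{The heat flow}
The following is Thm.~\ref{i:flow} in radial form. We use the convention $1/\infty=0$.

\begin{thm}\label{t:flow}
Let $F\in\Conv$ and $\tau\in(0,\infty]$, and let $f$ be the $K$-invariant function with $f^\flat(H)=e^{-|H|^2/4\tau-F(H)}$. Then $e^{\dist(o,\cdot)^2/4(\tau+t)}P_tf$ is log-concave on $M$ for every $t>0$.
\end{thm}

\begin{proof}
By \eqref{e:moreau} and dominated convergence, we may assume that $F$ is finite. Then $f$ is positive, bounded and continuous. Define
\[
h_s:=e^{-\dist(o,\cdot)^2/4(\tau+s)},\qquad q_s:=(P_sf/h_s)^\flat,\qquad
J(H):=r+\sum_{\alpha\in\Sigma^+}m_\alpha\ip\alpha H\coth\ip\alpha H .
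\]
The function $v\coth v$ is smooth, even and at least $1$ on $\R$. It is convex, because its second derivative is $2(v\coth v-1)/\sinh^2v$. Therefore $J$ is positive and belongs to $\Conv$.

\paragraph{The equation for $q$}
By \eqref{e:rad},
\begin{equation}\label{e:super}
(\partial_sh_s-\Delta h_s)^\flat=\frac{J}{2(\tau+s)}\,h_s^\flat\ \ge0 .
\end{equation}
Thus $(h_{s-u}(Y_u))_{0\le u\le s}$ is a bounded supermartingale, and $P_sh_0\le h_s$. Since $f\le e^{-F(0)}h_0$, we obtain $0<q_s\le e^{-F(0)}$. The function $q$ is continuous on $[0,\infty)\times\fa$ and smooth for $s>0$. By \eqref{e:rad} and \eqref{e:super}, it solves on $C$
\begin{equation}\label{e:q}
\partial_sq=\Delta_\fa q+\Bigl\langle b-\frac H{\tau+s},\nabla q\Bigr\rangle-\frac J{2(\tau+s)}\,q,\qquad q_0=e^{-F}.
\end{equation}

\paragraph{Log-concavity in the chamber}
Take $\kappa(s)=1/(\tau+t-s)$ in \eqref{e:ito}, and let $Z=Z[H+\sqrt2B]$ with $H\in C$. By It\^o's formula and \eqref{e:q},
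\[
q_{t-s}(Z_s)\exp\Bigl(-\frac12\int_0^s\kappa(u)J(Z_u)\diff u\Bigr)
\]
is a local martingale on $[0,t)$. It is bounded and continuous up to $s=t$. Hence $q_t(H)=\E\,e^{-\Phi(H+\sqrt2B)}$, and $q_t$ is log-concave on $C$ by Cor.~\ref{c:FK}.

\paragraph{Extension across the walls}
The function $-\log q_t$ is smooth and $W$-invariant on $\fa$. Its Hessian is nonnegative on the dense set $WC$, and hence everywhere. Thus $-\log q_t\in\Conv$, and Lem.~\ref{l:inv}(c) gives the claim.
\end{proof}

\subsection{The heat kernel}

\begin{thm}\label{t:kernel}
For every $t>0$ there is a finite $F_t\in\Conv$ such that
\[
-\log p_t(x,y)=\frac{\dist(x,y)^2}{4t}+F_t(\sigma(x,y)).
\]
Both terms on the right are convex on $M\times M$, and \eqref{e:hess} holds.
\end{thm}

\begin{proof}
Let $f_\tau$ be the probability density on $M$ proportional to $e^{-\dist(o,\cdot)^2/4\tau}$. The volume of balls grows at most exponentially, so $f_\tau$ is well defined and converges weakly to $\delta_o$ as $\tau\downarrow0$. Since $p_t(x,\cdot)$ is bounded and continuous,
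\[
e^{\dist(o,x)^2/4(\tau+t)}P_tf_\tau(x)\longrightarrow e^{\dist(o,x)^2/4t}p_t(o,x),\qquad x\in M .
\]
The left-hand side is log-concave by Thm.~\ref{t:flow}. Therefore $F_t:=-\log p_t^\flat-|\cdot|^2/4t$ belongs to $\Conv$. The convexity on $M\times M$ follows from Lem.~\ref{l:inv}(c). Finally, $\Hess\dist(x,\cdot)^2\ge2\met$ because $M$ is a Cartan--Hadamard manifold. This gives \eqref{e:hess}.
\end{proof}

\begin{prop}[Optimality]\label{p:sharp}
If $-\Hess\log p_t(x,\cdot)\ge c\,\met$ on $M$, then $c\le1/2t$.
\end{prop}

\begin{proof}
By homogeneity we may take $x=e^Ho$ with $H\in C$. Suppose that $c>1/2t$, and choose $c'\in(1/4t,c/2)$. By Thm.~\ref{t:kernel}, $p_t(x,\cdot)$ is maximal at $x$. Hence $p_t(x,y)\le p_t(x,x)e^{-c\,\dist(x,y)^2/2}$, and the exponential volume bound gives $\E_x\,e^{c'\dist(x,Y_t)^2}<\infty$.

Let $\xi\in\Cb$ be a unit vector. Since $\ip\xi b\ge0$ and $\ip\xi H\ge0$, equation \eqref{e:sde} yields
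\[
\dist(x,Y_t)\ge\ip\xi{Z_t}-|H|\ge\sqrt2\ip\xi{B_t}-|H| .
\]
The variable $\sqrt2\ip\xi{B_t}$ is Gaussian with variance $2t$. As $c'>1/4t$, the expectation above is infinite, a contradiction.
\end{proof}

\subsection{Ground states and diffusion means}\label{ss:ground}

\begin{proof}[Proof of Cor.~\ref{i:ground}]
(a): The spherical inversion formula \cite{Gan} states that
\[
p_t(o,x)=c_M\int_\fa e^{-t(|\lambda|^2+|\rho|^2)}\varphi_\lambda(x)\,|\mathbf c(\lambda)|^{-2}\diff\lambda .
\]
Here $\varphi_\lambda(x)$ is continuous in $\lambda$, $|\varphi_\lambda|\le1=\varphi_\lambda(o)$, and the density $|\mathbf c|^{-2}$ is positive almost everywhere and polynomially bounded. The probability measures proportional to $e^{-t|\lambda|^2}|\mathbf c(\lambda)|^{-2}\diff\lambda$ thus converge to $\delta_0$ as $t\to\infty$. Hence $\varphi_0=\lim_{t\to\infty}p_t(o,\cdot)/p_t(o,o)$, which is log-concave by Thm.~\ref{t:kernel}.

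(b): Let $\Omega$ be the domain and $T$ the exit time of $Y$ from $\Omega$. The function $\mathbf 1_{\overline\Omega}$ is $K$-invariant, upper semicontinuous and log-concave. We alternately multiply by it and apply Thm.~\ref{t:flow} with $\tau=\infty$. This shows that
\[
x\longmapsto\PP_x\bigl(Y_{jt/2^m}\in\overline\Omega\ \text{ for }1\le j\le2^m\bigr)
\]
is log-concave. As $m\to\infty$, it decreases to $\PP_x(Y_s\in\overline\Omega\text{ for all }s\le t)$. For $x\in\Omega$ this equals $\PP_x(T>t)$, because a convex domain satisfies the exterior cone condition and its boundary has measure zero. Let $\lambda_1$ be the first Dirichlet eigenvalue. By the eigenfunction expansion, $e^{\lambda_1t}\PP_x(T>t)$ converges pointwise, as $t\to\infty$, to a positive multiple of the first eigenfunction.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{i:mean}]
The Ricci curvature of $M$ is bounded below. The Harnack inequality of \cite{LY} and the homogeneity of $M$ therefore give $|\log p_t(x,y)|\le c_t(1+\dist(x,y)^2)$. Hence $L_t$ is finite and continuous. By Thm.~\ref{t:kernel}, $L_t(y)\to\infty$ as $\dist(o,y)\to\infty$, so a minimiser $y_t$ exists. Let $c$ be the geodesic from $y_t$ to $y$. By \eqref{e:hess},
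\[
L_t(y_t)\le L_t(c(\theta))\le(1-\theta)L_t(y_t)+\theta L_t(y)-\theta(1-\theta)\frac{\dist(y,y_t)^2}{4t}.
\]
Subtracting $L_t(y_t)$, dividing by $\theta$ and letting $\theta\downarrow0$ gives the stated inequality, and hence uniqueness.
\end{proof}

\section{Green functions}\label{s:green}
Fix $a\ge0$ and put $u:=R_a(o,\cdot)^\flat$. We recall some standard properties of the resolvent kernel; see, e.g., \cite{AJ}. The function $u$ is positive and smooth on $\fa\setminus\{0\}$, and it tends to $0$ at infinity. As $H\to0$, it is asymptotic to $E(|H|)$, where $E$ is the decreasing radial profile of the Euclidean fundamental solution in dimension $\dim M\ge2$. Moreover, $\Delta R_a(o,\cdot)=aR_a(o,\cdot)$ away from $o$.

\begin{lem}\label{l:mono}
The function $u$ is $\preceq$-decreasing on $\Cb$. For $H\in\Cb\setminus\{0\}$ and $\alpha\in\Sigma^+$, we have $\ip\alpha{\nabla u(H)}<0$ if $\ip\alpha H>0$, and $\ip\alpha{\nabla u(H)}=0$ otherwise. In particular, $\nabla u(H)\ne0$.
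\end{lem}

\begin{proof}
Each $p_t^\flat$ is $\preceq$-decreasing by Thm.~\ref{t:kernel} and Lem.~\ref{l:inv}(a), and hence so is $u$. The function $-\log p_t^\flat$ has positive definite Hessian and is invariant under the reflection in $\alpha^\perp$. If $\ip\alpha H>0$, it follows that $s\mapsto p_t^\flat(H+s\alpha)$ has negative derivative for $s\ge0$. Fatou's lemma, applied to the difference quotients, gives
\[
-\ip\alpha{\nabla u(H)}\ge-\int_0^\infty e^{-at}\ip\alpha{\nabla p_t^\flat(H)}\diff t>0 .
\]
If $\ip\alpha H=0$, the derivative vanishes by symmetry.
\end{proof}

\begin{prop}\label{p:quasi}
For all $x,y\in\Cb$, we have $u\bigl(\frac{x+y}2\bigr)\ge\min\{u(x),u(y)\}$.
\end{prop}

\begin{proof}
Suppose not. Then there is $\Lambda>1$ such that
\[
\Theta(x,y):=\min\{u(x),u(y)\}-\Lambda\,u\Bigl(\frac{x+y}2\Bigr),\qquad x+y\ne0,
\]
is positive somewhere on $\Cb\times\Cb$. Note that on $\Cb\times\Cb$, the equality $x+y=0$ holds only at $(0,0)$.

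\paragraph{Existence of a maximum}
Let $\varrho=\max\{|x|,|y|\}$. As $\varrho\to\infty$ we have $\limsup\Theta\le0$. As $\varrho\to0$, the bound $|x+y|/2\le\varrho$ gives $\Theta\le(1-\Lambda+o(1))E(\varrho)\to-\infty$. Hence $\Theta$ attains a positive maximum over $(\Cb\times\Cb)\setminus\{(0,0)\}$ at some pair $(x,y)$. By \eqref{e:sub} and Lem.~\ref{l:mono}, replacing both arguments by their representatives in $\Cb$ does not decrease $\Theta$. So $(x,y)$ is also a maximum among all pairs in $\fa\times\fa$ with non-zero sum. Put $z=(x+y)/2$. Since $\Lambda>1$, we have $x\ne y$.

\paragraph{First variation}
If $u(x)<u(y)$, varying $y$ gives $\nabla u(z)=0$, contrary to Lem.~\ref{l:mono}. By symmetry, $u(x)=u(y)=:\ell$. In particular $x,y\ne0$, and $\Lambda u(z)<\ell$.

If $\ip{\nabla u(x)}\xi>0$, then moving $x$ slightly in the direction $\xi$ does not change the minimum in $\Theta$, so $\ip{\nabla u(z)}\xi\ge0$. The same holds for $y$. It follows that the unit vector $\nu=-\nabla u/|\nabla u|$ is the same at $x$, $y$ and $z$. Set
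\[
k_x:=|\nabla u(x)|^{-1},\qquad k_y:=|\nabla u(y)|^{-1},\qquad k:=\tfrac12(k_x+k_y).
\]

\paragraph{Second variation}
Fix $\xi\in\fa$. By the implicit function theorem there is a smooth curve $x(s)=x+sk_x\xi+\eta_x(s)\nu$ with $\eta_x(0)=0$ and $u(x(s))=\ell-s\ip\nu\xi$. Differentiating twice gives
\[
\eta_x'(0)=0,\qquad\eta_x''(0)=k_x^3\Hess u(x)(\xi,\xi).
\]
Define $y(s)$ in the same way, and let $z(s)$ be the midpoint of $x(s)$ and $y(s)$. The function $\ell-s\ip\nu\xi-\Lambda u(z(s))$ is maximal at $s=0$. Its first derivative, for $\xi=\nu$, gives $\Lambda|\nabla u(z)|=1/k$. Its second derivative gives
\[
k^2\Hess u(z)(\xi,\xi)\ge\tfrac12|\nabla u(z)|\bigl(\eta_x''(0)+\eta_y''(0)\bigr).
\]
Multiplying by $\Lambda k$, we obtain the inequality of quadratic forms
\begin{equation}\label{e:matrix}
\Lambda k^3\Hess u(z)\ \ge\ \tfrac12\bigl(k_x^3\Hess u(x)+k_y^3\Hess u(y)\bigr).
\end{equation}

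\paragraph{The contradiction}
Let $\Sigma'=\{\alpha\in\Sigma^+:\ip\alpha\nu>0\}$. By Lem.~\ref{l:mono}, at each of the points $x,y,z$ the roots in $\Sigma'$ are positive and the other positive roots vanish. By \S\ref{ss:rad}, the equation for $u$ at each $H\in\{x,y,z\}$ reads
\[
\Delta_\fa u+\sum_{\alpha\in\Sigma^+\setminus\Sigma'}\frac{m_\alpha}{|\alpha|^2}\Hess u(\alpha,\alpha)
=au+|\nabla u|\sum_{\alpha\in\Sigma'}\frac{m_\alpha\ip\alpha\nu}{\tanh\ip\alpha H}.
\]
The left-hand side is the same positive linear functional of $\Hess u$ at the three points. Applying this functional to \eqref{e:matrix} yields
\begin{multline}\label{e:contra}
a\Bigl(k^3\Lambda u(z)-\frac{k_x^3+k_y^3}2\,\ell\Bigr)\\
+\sum_{\alpha\in\Sigma'}m_\alpha\ip\alpha\nu\biggl(\frac{k^2}{\tanh\ip\alpha z}-\frac{k_x^2}{2\tanh\ip\alpha x}-\frac{k_y^2}{2\tanh\ip\alpha y}\biggr)\ge0 .
\end{multline}
The first term is nonpositive, since $\Lambda u(z)<\ell$ and $k^3\le(k_x^3+k_y^3)/2$. The function $(k,v)\mapsto k^2/v$ is convex for $v>0$, and $\tanh$ is strictly concave on $(0,\infty)$. Hence each term of the sum is nonpositive, and it is negative when $\ip\alpha x\ne\ip\alpha y$. Such a root exists because $x\ne y$, and it necessarily belongs to $\Sigma'$. This contradicts \eqref{e:contra}.
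\end{proof}

\begin{proof}[Proof of Thm.~\ref{i:green}]
Let $(x_\theta,y_\theta)$ be a geodesic in $M\times M$, and put $H_\theta=\sigma(x_\theta,y_\theta)$. By Lem.~\ref{l:inv}(b), Lem.~\ref{l:mono} and Prop.~\ref{p:quasi},
\[
u(H_{1/2})\ge u\Bigl(\frac{H_0+H_1}2\Bigr)\ge\min\{u(H_0),u(H_1)\}.
\]
Thus the closed set $\{R_a\ge c\}$ contains the midpoint of any two of its points, and so it is convex.
\end{proof}

\section{Generalisation}\label{s:conv}
In this section we prove Thm.~\ref{i:conv}. We may assume that $f_i^\flat=e^{-F_i}$ with $F_1,F_2\in\Conv$. The convolution is the $K$-invariant function
\[
(f_1*f_2)(x)=\int_Me^{-F_1(\sigma(o,y))-F_2(\sigma(y,x))}\diff y .
\]

\subsection{Reduction to horocyclic integrals}
Replace $(F_1,F_2)$ by $(F_1^{(j)}+\varepsilon|\cdot|^2,F_2^{(j)})$, with $F_i^{(j)}$ as in \eqref{e:moreau}. The original convolution is recovered by letting $j\to\infty$ (dominated convergence) and then $\varepsilon\downarrow0$ (monotone convergence). We may thus assume that $F_1,F_2$ are finite and that $F_1\ge\varepsilon|\cdot|^2+F_1(0)$. Then $f_1*f_2$ is positive and continuous. By Lem.~\ref{l:inv}(c), it suffices to prove that $(f_1*f_2)^\flat$ is log-concave.

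Let $\fn$ be the sum of the positive root spaces. In the Iwasawa coordinates $y=e^Xe^Zo$, with $X\in\fn$ and $Z\in\fa$, the volume is a multiple of $e^{-2\ip\rho Z}\diff X\diff Z$. Hence $(f_1*f_2)^\flat(H)$ is a multiple of $\int_\fa e^{-2\ip\rho Z}I(H,Z)\diff Z$, where
\begin{equation}\label{e:I}
I(H,Z):=\int_\fn e^{-\phi(H,Z,X)}\diff X,\qquad
\phi:=F_1\bigl(\sigma(e^Xe^Z)\bigr)+F_2\bigl(\sigma(e^{-Z}e^{-X}e^H)\bigr).
\end{equation}
The integral $I$ is finite. Indeed, $\operatorname{ad}X$ is a polynomial in $\Ad e^X$, so that $|\sigma(e^Xe^Z)|\ge c\log(1+|X|)-c_Z$ for some $c>0$. By Thm.~\ref{t:pre}, Thm.~\ref{i:conv} follows once $I$ is shown to be log-concave on $\fa\times\fa$.

\subsection{Complex groups}

\begin{prop}
If $G$ is complex, then $I$ is log-concave.
\end{prop}

\begin{proof}
In this case $\fn$ is a complex vector space, $\fh=\fa+i\fa$ is a Cartan subalgebra, and $e^{i\fa}\subset K$. By Lem.~\ref{l:inv}(a) and \eqref{e:rep}, each $F_j\circ\sigma$ is a supremum of functions of the form $\sum_ic_i\log\|\pi_i\|+\mathrm{const}$, with $c_i\ge0$ and $\pi_i$ holomorphic. Being continuous, it is plurisubharmonic on $G$. Thus the formula for $\phi$ in \eqref{e:I} defines a plurisubharmonic function on $\fh\times\fh\times\fn$. As $\sigma$ is $K$-bi-invariant, $\phi$ does not depend on the imaginary parts of $H$ and $Z$.

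Let $H_0=\omega_1+\dots+\omega_r$. The elements $e^{i\vartheta H_0}\in K$ commute with $e^{\fh}$, so $\phi$ is invariant under $X\mapsto\Ad(e^{i\vartheta H_0})X$. This map preserves Lebesgue measure. It multiplies the root space of $\alpha$ by $e^{i\vartheta\ip\alpha{H_0}}$, where $\ip\alpha{H_0}$ is a positive integer. Every entire function $h$ on $\fn$ therefore has mean $h(0)$ on each orbit of this circle action. By the Cauchy--Schwarz inequality on each orbit,
\[
|h(0)|^2\,I(H,Z)\le\int_\fn|h|^2e^{-\phi(H,Z,\cdot)},
\]
with equality for constant $h$. The Bergman kernel in Thm.~\ref{t:ber} is thus $1/I$. Hence $-\log I$ is plurisubharmonic on $\fh\times\fh$. It is finite and independent of the imaginary parts, and so it is convex on $\fa\times\fa$.
\end{proof}

\subsection{Rank one}

\begin{prop}
If $M$ has rank one, then $I$ is log-concave.
\end{prop}

\begin{proof}
Rescale the metric so that the simple root $\alpha$ has length one, and identify $\fa$ with $\R$ by $\alpha$. Write $X=X_1+X_2\in\mathfrak g_\alpha\oplus\mathfrak g_{2\alpha}$. For suitable Euclidean norms on the two root spaces, one has \cite[Ch.~II, \S6]{Hel2}
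\begin{equation}\label{e:dist}
\cosh^2\dist(o,e^Xe^Zo)=\bigl(\cosh Z+e^{-Z}|X_1|^2\bigr)^2+e^{-2Z}|X_2|^2 .
\end{equation}

Consider $\Psi(p,q):=\arcosh(\cosh p+e^q)$ on $\R^2$. Its epigraph is
\[
\Bigl\{(p,q,d):\ d>|p|,\ \ q\le\log2+\log\sinh\frac{d+p}2+\log\sinh\frac{d-p}2\Bigr\},
\]
which is convex because $\log\sinh$ is concave. Thus $\Psi$ is convex. It is also positive, and increasing in $p$ for $p\ge0$. Put $|X_1|=e^{v_1}$ and $|X_2|=e^{v_2}$. By \eqref{e:dist} and the identity $\cosh2d=2\cosh^2d-1$, the distance $\dist(o,e^Xe^Zo)$ equals
\[
D(Z,v_1,v_2):=\tfrac12\Psi\bigl(2\Psi(Z,2v_1-Z),\,2v_2-2Z+\log2\bigr),
\]
and $D$ is convex on $\R^3$.

Since $\Ad(e^{-H})X=e^{-H}X_1+e^{-2H}X_2$, the distance from $e^Xe^Zo$ to $e^Ho$ is $D(Z-H,v_1-H,v_2-2H)$. In polar coordinates, $I(H,Z)$ is therefore a multiple of
\[
\int_{\R^2}e^{-F_1(D(Z,v_1,v_2))-F_2(D(Z-H,\,v_1-H,\,v_2-2H))}\,e^{m_\alpha v_1+m_{2\alpha}v_2}\diff v_1\diff v_2 .
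\]
The functions $F_i$ are convex and nondecreasing on $\R_+$. The integrand is thus log-concave in $(H,Z,v_1,v_2)$, and Thm.~\ref{t:pre} applies. If $\mathfrak g_{2\alpha}=0$, the same argument works without $v_2$ and with $D=\Psi(Z,2v_1-Z)$.
\end{proof}

\appendix
\section{}

\begin{proof}[Proof of Lem.~\ref{l:exist}]
We use the bound $0\le\ip{b(H)}H\le c(1+|H|)$ on $C$, which follows from $v\coth v\le1+v$ for $v>0$.

(a): Let $\gamma\in\mathcal D$. Choose a globally Lipschitz vector field $\tilde b$ that equals $b$ on a neighbourhood $U\subset C$ of the compact range of $Z[\gamma]$. With $\tilde b$ in place of $b$, equation \eqref{e:ito} is solvable for every continuous path. By Gronwall's lemma, the solution is Lipschitz in the path for the uniform norm. For paths close to $\gamma$ it stays in $U$, and hence it solves \eqref{e:ito}.

(b): Let $Z$ be the maximal solution in $C$. Almost everywhere on its interval of existence,
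\[
\frac12\frac{\diff}{\diff s}|Z_s|^2\le|Z_s||\dot\gamma_s|+c(1+|Z_s|),
\]
so $Z$ is bounded. Let $V(H)=-\sum_{\alpha\in\Sigma^+}m_\alpha\log\sinh\ip\alpha H$, so that $b=-\nabla V$. Then
\[
\frac{\diff}{\diff s}V(Z_s)=-|b(Z_s)|^2-\ip{b(Z_s)}{\dot\gamma_s-\kappa(s)Z_s}\le\frac14|\dot\gamma_s-\kappa(s)Z_s|^2 .
\]
Thus $V(Z_s)$ is bounded above. A bounded subset of $C$ on which $V$ is bounded above is relatively compact in $C$. Hence $Z$ extends to $[0,t]$.

(c): For $\kappa=0$ the statement is contained in \S\ref{ss:rad}. In general, let $Z$ be the maximal solution driven by $H+\sqrt2B$, and let $T_R$ be the first time at which $|Z|=R$, where $R>|H|$. Add the bounded drift $-\kappa(s)Z_s\mathbf 1_{\{|Z_s|\le R\}}$ to \eqref{e:sde}. By Girsanov's theorem, the resulting equation has a weak solution that stays in $C$ on $[0,t]$. Until its norm reaches $R$, this solution coincides with the pathwise solution of \eqref{e:ito} for its own Brownian motion. Therefore $Z$ almost surely exists in $C$ up to time $t\wedge T_R$.

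By It\^o's formula, the drift of $|Z_s|^2$ is at most $2r+2c(1+|Z_s|)$. Gronwall's lemma gives $\E|Z_{t\wedge T_R}|^2\le c'$ with $c'$ independent of $R$. Hence $\PP(T_R\le t)\le c'/R^2$, and we conclude by letting $R\to\infty$.
\end{proof}

\end{document}
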